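\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Hilbert transforms along polynomial curves]{Hilbert transforms along variable polynomial curves: Stein's conjecture in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert transform along the variable plane curve $(t,u_1(x)t+\dots+u_d(x)t^d)$ is bounded on $L^2$ whenever the coefficients are Lipschitz with small Lipschitz norm. No curvature is assumed, and regularity is needed only in the second variable. The case $d=1$ is Stein's conjecture on Lipschitz vector fields, which was proved recently. The case of coefficients that do not depend on the second variable is the polynomial Carleson theorem on $L^2(\R)$.
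\end{abstract}

\maketitle

\section{introduction}

Let $d\ge1$, let $u_1,\dots,u_d:\R^2\to\R$ be Borel functions, and put $P_x(t)=\sum_{j=1}^du_j(x)t^j$ for $x=(x_1,x_2)$. We study
\begin{equation}\label{H}
H^Pf(x)={\rm p.v.}\int_{-1}^1f\big(x_1-t,x_2-P_x(t)\big)\,\frac{dt}t,
\end{equation}
the Hilbert transform along the variable polynomial curve $(t,P_x(t))$.

For $d=1$ the curves are lines, and Stein \cite{Stein} asked whether \eqref{H} is bounded when $u_1$ has small Lipschitz norm. Lacey and Li \cite{LL06,LL10} proved single annulus estimates for $p>2$ and a weak $L^2$ bound for a Lipschitz--Kakeya maximal function. Bateman \cite{Bat} and Bateman and Thiele \cite{BT} treated fields depending only on $x_1$. Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ} reduced the $L^2$ problem to a single frequency band. The conjecture was proved on $L^2$ in the recent preprint \cite{OAI}. Long \cite{Long} obtained the range $2\le p<\infty$, with regularity in $x_2$ only, and also the $L^2$ maximal inequality in Zygmund's conjecture; see also Li and Zhang \cite{LZ}. All of these results concern straight lines or flat disks.

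Our main result allows curves of any degree.

\begin{theorem}\label{main}
Assume that
\begin{equation}\label{lip}
\sum_{j=1}^d|u_j(s,y)-u_j(s,y')|\le\tfrac12|y-y'|\qquad\text{for all }s,y,y'\in\R.
\end{equation}
Then the following hold for Schwartz functions $f$.
\begin{enumerate}
\item[\rm(i)] $\|H^Pf\|_2\lesssim_d\|f\|_2$.
\item[\rm(ii)] If $\widehat f$ is supported in a band $\{R\le|\xi_2|\le2R\}$, then $\|H^Pf\|_p\lesssim_{d,p}\|f\|_p$ for $2\le p<\infty$.
\end{enumerate}
The same bounds hold, uniformly in $\delta>0$, for the integrals over $\delta<|t|\le1$.
\end{theorem}

\begin{remark}\rm
The coefficients need not be bounded. After a dilation of $x_1$, any Lipschitz constant is allowed if $[-1,1]$ is shortened accordingly. If the $u_j$ depend only on $x_1$, then Plancherel's theorem in $x_2$ and scaling turn (i) into the $L^2(\R)$ bound for the polynomial Carleson operator, due to Lie \cite{Lie}; see also \cite{ZK}. Our proof assumes neither that theorem nor the case $d=1$.
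\end{remark}

\begin{corollary}
Let $\Omega\in L^1(S^{k-1})$ be odd. Let $u_\alpha$, $1\le|\alpha|\le d$, be Borel functions on $\R^k\times\R$ with $\sum_\alpha|u_\alpha(x,y)-u_\alpha(x,y')|\le|y-y'|/2$. Then the operator
\[
f\mapsto{\rm p.v.}\int_{|t|\le1}f\Big(x-t,\,y-\sum_\alpha u_\alpha(x,y)t^\alpha\Big)\frac{\Omega(t/|t|)}{|t|^k}\,dt
\]
is bounded on $L^2(\R^{k+1})$.
\end{corollary}

To see this, use polar coordinates and apply Theorem \ref{main} in the vertical planes parallel to each direction.

\bigskip

There is a parallel history for curved models. Real analytic families are covered by Stein and Street \cite{SS}, and smooth families of finite type by Christ, Nagel, Stein and Wainger \cite{CNSW}. For the curves $(t,u(x)[t]^\alpha)$ with $\alpha\ne1$, Guo, Hickman, Lie and Roos \cite{GHLR} treated measurable $u=u(x_1)$, and Lipschitz $u$ was treated in \cite{DGTZ}. Liu and Yu \cite{LY} extended the latter result to a general class of curves $(t,u(x)\gamma(t))$, for all $1<p<\infty$. These Lipschitz results have one variable coefficient and no linear term, and they rest on the decay given by local smoothing.

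There is no such decay for \eqref{H}. The class of operators in Theorem \ref{main} is invariant under every shear $(x_1,x_2)\mapsto(x_1,x_2+Q(x_1))$ with $\deg Q\le d$, so large curvature does not help. To our knowledge, Theorem \ref{main} is new already for the parabolas $(t,u_1(x)t+u_2(x)t^2)$. We do not prove $L^p$ bounds for the full operator when $p\ne2$, and we do not treat non-polynomial curves. Thus the theorem of \cite{LY} is not a special case of ours.

\bigskip

Let us describe the proof and say which ideas are borrowed. The overall plan comes from \cite{OAI}. One seeks a logarithmic gain in a restricted estimate on one band. One counts the directions of popular tubes, and iterates a Hilbert space valued Hausdorff--Young inequality, with constant one and an improved exponent, along a hierarchy of directions. Lemma \ref{HY} is a variant of the inequality in \cite{OAI}. Lemma \ref{overlap} is a curved version, with cruder constants, of the covering theorem of Lacey and Li \cite{LL10}. We also use Petermichl's dyadic shift \cite{Pet}, the exceptional set scheme of Carleson \cite{Car}, and a $TT^*$ argument in the spirit of Fefferman \cite{Fef} and Lie \cite{Lie}.

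Three things are done differently. First, curved wave packets are not localized in disjoint frequency boxes, so the usual size estimates are not available. We obtain orthogonality from \eqref{lip} instead, and use it to dominate the singular integral pointwise by an oscillatory maximal function. Second, curves can be tangent. We show that a given column can witness tangencies at only a few scales, which makes tangencies rare. Third, we work with tubes that are so wide, compared with the wavelength, that the directions through a typical point split into clusters with true gaps between them. The iteration then becomes a telescoping sum. To use wide tubes we have to bundle thin tubes of unrelated lengths, and this is done by a ranking procedure.

\bigskip

Section 2 contains the basic properties of the curves and the orthogonality estimate. Section 3 is about the geometry of popular tubes, and Section 4 proves the key vector valued estimate. In Section 5 we prove Theorem \ref{main}, assuming three lemmas whose proofs occupy Sections 6, 7 and 8. Apart from classical facts, the only external result that we use is \cite[Theorem 1.1]{DGTZ}.

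\bigskip

Constants implicit in $\lesssim$ may depend on $d$. When a small parameter $\la$ is present, we put $L=\log(1/\la)$ and write $A\lessapprox A'$ for $A\le L^CA'$, where $C$ depends only on $d$ and on exponents fixed before $\la$. The symbol $|\cdot|$ denotes measure or cardinality, and $*_2$ denotes convolution in the second variable.

\section{some properties of the curves}

All polynomials below are real and have degree at most $d$. For an interval $I$ put $\|Q\|_I=|I|\sup_I|Q'|$. This seminorm bounds the oscillation of $Q$ on $I$, and
\begin{equation}\label{mono}
\|Q\|_J\le\frac{|J|}{|I|}\|Q\|_I\qquad(J\subset I).
\end{equation}
We use the inequalities of Markov and Remez: for $Q\ne0$,
\begin{equation}\label{MR}
\|Q\|_I\lesssim\sup_I|Q|,\qquad\big|\{s\in I:|Q(s)|\le\tau\sup_I|Q|\}\big|\lesssim\tau^{1/d}|I|.
\end{equation}

The curve through $x$ is the graph of $\G_x(s)=x_2-P_x(x_1-s)$. By \eqref{lip},
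\begin{equation}\label{par}
\|\G_{(s,y)}-\G_{(s,y')}\|_I\le d\,|I|\,|y-y'|\qquad(s\in I,\ |I|\le1).
\end{equation}
For $|s-s'|\le1$, the map $y\mapsto\G_{(s,y)}(s')$ is bi-Lipschitz with constants $1/2$ and $3/2$. In particular,
\begin{equation}\label{fixed}
\|f(x_1-t,x_2-P_x(t))\|_{L^p_x}\le2\|f\|_p\qquad(|t|\le1,\ 1\le p\le\infty).
\end{equation}

Fix a real $\psi\in C_c^\infty(-1,1)$ with $\int\psi=0$, $\|\psi\|_1+\|\psi'\|_1\le1$, and $\widehat\psi(\xi)\neq0$ for $1/2\le|\xi|\le3/2$. Except at the start of Section 5, $F$ is a Borel set of finite positive measure, and
\[
f=\psi*_2f_0,\qquad|f_0|\le1_F.
\]
Thus $|f|\le1$ and $|\partial_2f|\le1$. Put $a=1/(100d)$. Fix a translated and dilated dyadic grid whose intervals of generation $0$ have length in $[a/2,a]$, and fix a last generation $k_1$. No constant will depend on these choices. Let $I_k(s)$ be the interval of generation $k$ containing $s$, and define
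\[
X_I(\G)=\fint_If(s,\G(s))\,ds,\qquad X_k(x)=X_{I_k(x_1)}(\G_x),\qquad X^*(x)=\max_{0\le k\le k_1}|X_k(x)|.
\]

\begin{lemma}\label{schur}
Let $\varphi(h)=\int\psi(y+h)\psi(y)\,dy$. Let $\G$ be a polynomial, $s\in\R$, $K\ge1$ and $\eps\le a$, and put $\Delta_y=\G_{(s,y)}-\G$. Then
\[
\sum_{J\ni s,\ |J|\le\eps}\ \int_{\{y:\|\Delta_y\|_J>K\}}\Big|\fint_J\varphi(\Delta_y(t))\,dt\Big|\,dy\lesssim K^{-1/(4d)}+\eps^{1/d},
\]
where the sum is over dyadic intervals.
\end{lemma}

\begin{proof}
Put $\Delta=\Delta_{\G(s)}$ and $\omega=\|\Delta\|_J$. If $y$ contributes to the term $J$, then $|y-\G(s)|\le\|\Delta_y\|_J+2\le3\|\Delta_y\|_J$. By \eqref{par} this gives
\[
\omega\ge K/2,\qquad\|\Delta_y-\Delta\|_J\le6d|J|\omega.
\]
Let $\tau=\omega^{-1/4}+12d|J|$ and $B=\{t\in J:|\Delta'(t)|\le\tau\omega/|J|\}$. The set $B$ does not depend on $y$, and $|B|\lesssim\tau^{1/d}|J|$. Its complement in $J$ consists of $O(1)$ intervals, on which $|\Delta_y'|\ge\tau\omega/(2|J|)$ and $|\Delta_y''|\lesssim\omega/|J|^2$.

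The function $\varphi$ has a compactly supported primitive $\Phi$. On each of these intervals,
\[
\int\varphi(\Delta_y)=\Big[\frac{\Phi(\Delta_y)}{\Delta_y'}\Big]+\int\frac{\Phi(\Delta_y)\Delta_y''}{(\Delta_y')^2}.
\]
For each fixed $t$ we have $\int(|\varphi|+|\Phi|)(\Delta_y(t))\,dy\lesssim1$. So the term $J$ is
\[
\lesssim\tau^{1/d}+\omega^{-1/2}\lesssim\omega^{-1/(4d)}+|J|^{1/d}.
\]
By \eqref{mono}, $\omega$ at least doubles when $J$ is replaced by its parent. Both series are therefore geometric.
\end{proof}

A \emph{tube} is a pair $T=(I_T,\G_T)$ consisting of a dyadic interval and a polynomial. Its length is $|I_T|$, and we write
\[
T^w=\{(s,y):s\in I_T,\ |y-\G_T(s)|\le w\}.
\]

\begin{lemma}\label{cover}
Let $\mu>0$.
\begin{enumerate}
\item[\rm(i)] $|\{X^*>\mu\}|\lesssim\mu^{-2}|F|$.
\item[\rm(ii)] Let $K\ge1$. Suppose that to each $x$ in a measurable set $E$ we assign, measurably, an interval $I_x=I_k(x_1)$ with $0\le k\le k_1$, $|I_x|\le1/K$ and $|X_k(x)|>\mu$. Then there are finitely many tubes $T$ and disjoint sets $E_T\subset E$ such that
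\[
\sum_T|I_T|\le K|E|,\qquad\Big|E\setminus\bigcup_TE_T\Big|\lesssim K^{-1/(4d)}\mu^{-2}|F|,
\]
and every $x\in E_T$ satisfies
\begin{equation}\label{follow}
I_x\subset I_T,\qquad x\in T^{3K},\qquad\|\G_x-\G_T\|_{I_x}\le K.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E'$ be a set of finite measure with an assignment of intervals such that $|I_x|\le\eps\le a$ and $|X_{I_x}(\G_x)|>\mu$. Let $E'(T)$ be the set of $x\in E'$ satisfying \eqref{follow}. Suppose that $|E'(T)|\le\beta|I_T|$ for every $T=(I_x,\G_x)$ with $x\in E'$. For suitable unimodular $c(x)$, the function
\[
h(s,y)=\int_{E'}c(x)\frac{1_{I_x}(s)}{|I_x|}\psi(\G_x(s)-y)\,dx
\]
satisfies $\mu|E'|\le|F|^{1/2}\|h\|_2$. Also
\[
\|h\|_2^2\le2\int_{E'}\frac1{|I_x|}\int_{\{x'\in E':I_{x'}\subset I_x\}}\Big|\fint_{I_{x'}}\varphi(\G_{x'}-\G_x)\Big|\,dx'\,dx.
\]
A contributing point $x'$ with $\|\G_{x'}-\G_x\|_{I_{x'}}\le K$ lies in $E'((I_x,\G_x))$. For the other points, apply Lemma \ref{schur} with $s=x_1'$. We get
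\begin{equation}\label{TT}
\mu^2|E'|\lesssim\big(\beta+K^{-1/(4d)}+\eps^{1/d}\big)|F|.
\end{equation}

With $K=1$ and $\beta=6$ the supposition always holds, and (i) follows. For (ii), start with $E'=E$. As long as some $T=(I_x,\G_x)$ with $x\in E'$ has $|E'(T)|>|I_T|/K$, put $E_T=E'(T)$ and remove this set from $E'$. The process stops, because $|E|<\infty$ and the lengths are bounded below. Apply \eqref{TT} to what is left.
\end{proof}

\section{dyadic tubes}

In this section $\beta>0$ is smaller than a constant depending on $d$, and $w\ge1/\beta$. Families of tubes are finite and are listed in order of nonincreasing length.

\begin{definition}\rm
A tube $T$ is \emph{$\beta$-popular} if the set
\[
A(T)=\{s\in I_T:\|\G_{(s,\G_T(s))}-\G_T\|_{I_T}\le1/\beta\}
\]
has measure at least $\beta|I_T|$. A tube $T'$ is \emph{close} to $T$ if $I_{T'}\subset I_T$ and $\sup_{I_{T'}}|\G_{T'}-\G_T|\le\beta^{-3d}w$. A family is \emph{$(w,\beta)$-admissible} if its tubes are $\beta$-popular, have length at most $\beta^{3d}/w$, and none is close to another.
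\end{definition}

\begin{lemma}\label{split}
Let $\T$ be a family of $\beta$-popular tubes of length at most $\beta^{3d}/w$. Suppose that for each $T\in\T$, the tubes close to $T$ have total length at most $\Lambda|I_T|$. Then $\T$ is a disjoint union of admissible families $\T_0,\T_1,\dots$ such that $\bigcup_{j\ge k}\T_j$ has total length at most $e^{-k/\Lambda}\sum_\T|I_T|$.
\end{lemma}

\begin{proof}
Go through the list, and put a tube in $\T_0$ unless it is close to one that is already there. Then $\T_0$ carries at least the fraction $1/\Lambda$ of the total length. Repeat with the remaining tubes.
\end{proof}

For the rest of the section, $\T$ is admissible. Put
\[
\T(z)=\{T\in\T:z\in T^w\},\qquad N(z)=|\T(z)|,\qquad V=w\sum_\T|I_T|.
\]
We begin with two consequences of \eqref{par}. First, the sets $\{(s,y)\in T^w:s\in A(T)\}$ are pairwise disjoint. Indeed, a common point would give $|\G_T-\G_{T'}|\le5w$ on the shorter interval. Second, for each interval $I$,
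\begin{equation}\label{single}
\sum_{T:\,I_T=I}1_{T^w}\le1/\beta.
\end{equation}
To see this, suppose that two such tubes meet and that $s\in A(T)\cap A(T')$. Then $h=|\G_T(s)-\G_{T'}(s)|$ satisfies $h\le2w+2/\beta+d|I|h$, and it follows that the tubes are close. So the tubes over $I$ through one point have disjoint sets $A(T)$.

Now fix $T_0\in\T$. Let $\T[T_0]$ be the set of $T\ne T_0$ with $I_T\subset I_{T_0}$ and $T^w\cap T_0^w\ne\emptyset$. Put
\[
\Delta_T=\G_T-\G_{T_0},\qquad\sigma_T=\sup_{I_T}|\Delta_T'|,\qquad Q_s=\G_{(s,\G_{T_0}(s))}-\G_{T_0}.
\]
Since $T\in\T[T_0]$ meets $T_0$ and is not close to it,
\begin{equation}\label{angle}
\|\Delta_T\|_{I_T}\ge\tfrac12\beta^{-3d}w,\qquad\sup_{I_T}|\Delta_T|\le2\|\Delta_T\|_{I_T}.
\end{equation}
Hence \eqref{par} gives
\begin{equation}\label{witness}
\sup_{I_T}|Q_s'-\Delta_T'|\le\eta\sigma_T\quad\text{for }s\in A(T),\qquad\text{where }\eta=4d\beta^{3d-1}/w\le4d\beta^{3d}.
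\end{equation}
By \eqref{MR}, the set $A'(T)=\{s\in A(T):|\Delta_T'(s)|\ge2\beta^{2d}\sigma_T\}$ has measure at least $\beta|I_T|/2$. Moreover,
\begin{equation}\label{size}
\beta^{2d}\sigma_T\le|Q_s'(s)|\le2\sigma_T\qquad\text{for }s\in A'(T).
\end{equation}

Call $T\in\T[T_0]$ \emph{straight} if $|\Delta_T'|\ge\sigma_T/2$ on $I_T$, and \emph{bent} otherwise. If $T$ is bent and $s\in A'(T)$, then $Q_s'$ oscillates by at least $\sigma_T/3$ on $I_T$. With \eqref{MR} and \eqref{size}, this gives
\[
0<|Q_s'(s)|\lesssim\|Q_s'\|_{I_T}\lesssim\beta^{-2d}|Q_s'(s)|.
\]
For a given $s$, \eqref{mono} shows that only $O(\log(1/\beta))$ dyadic intervals containing $s$ have this property. So the set $\mathcal I$ of intervals of bent tubes satisfies
\begin{equation}\label{bent}
\sum_{I\in\mathcal I}|I|\lesssim\beta^{-2}|I_{T_0}|.
\end{equation}

\begin{lemma}\label{overlap}
$\|N\|_2^2\lesssim\beta^{-5}V$.
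\end{lemma}

\begin{proof}
Let $M_2$ be the uncentered maximal operator in the second variable. Go through the list, and select $T$ unless $T^w\subset\{M_2(\sum1_{(T')^w})>1\}$, where the sum is over the tubes already selected. By the weak $(1,1)$ inequality and the disjointness noted above, the selected tubes carry a fraction $\gtrsim\beta$ of the total length. We claim that for each selected $T_0$,
\begin{equation}\label{row}
\sum_{T\in\T[T_0]\text{ selected}}|T^w\cap T_0^w|\lesssim\beta^{-3}w|I_{T_0}|.
\end{equation}
Then the counting function of the selected tubes has $L^2$ norm $\lesssim(\beta^{-3}V)^{1/2}$. Repeating the selection on the remaining tubes and summing a geometric series proves the lemma.

By \eqref{single} and \eqref{bent}, the bent tubes satisfy \eqref{row}. Fix a power of two $\sigma$, and consider the selected straight tubes with $\sigma\le\sigma_T<2\sigma$. Each of them has $|T^w\cap T_0^w|\lesssim w^2/\sigma$. Let $O_\sigma$ be the union of their intervals. By \eqref{size},
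\[
\sum_\sigma|O_\sigma|\le\frac2\beta\sum_\sigma\big|\{s\in I_{T_0}:\beta^{2d}\sigma\le|Q_s'(s)|\le4\sigma\}\big|\lesssim\beta^{-2}|I_{T_0}|.
\]
So it is enough to show that the number of these tubes is $\lesssim\beta^{-1}\sigma|O_\sigma|/w$.

For each of them choose $s_T\in I_T$ with $|\Delta_T(s_T)|\le2w$. Consider only dyadic $J$ with $\sigma|J|\ge w$; by \eqref{angle} every $I_T$ qualifies. Let $\nu(J)$ be the number of our tubes with $s_T\in J\subset I_T$, and call $J$ heavy if $\nu(J)>10\sigma|J|/w$. Over $J$, every one of our tubes with $s_T\in J$ lies in the region $|y-\G_{T_0}(s)|\le5\sigma|J|$. If $J$ is heavy, the sum of the indicators of the tubes counted by $\nu(J)$ has average more than $1$ on each vertical section of this region. By the selection rule, none of our tubes then has $I_T\subsetneq J$.

Let $J$ be a maximal heavy interval. Among the tubes with $s_T\in J$, at most $20\sigma|J|/w$ have $I_T\supsetneq J$, because the parent of $J$ is not heavy. By \eqref{single}, $O(\beta^{-1}\sigma|J|/w)$ of them have $I_T=J$. The remaining points $s_T$ are covered by intervals of the least allowed length, which are not heavy. All the intervals used lie in $O_\sigma$, and the count follows.
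\end{proof}

\begin{lemma}\label{generic}
Let $2\le K\le1/\eta$ and $D\ge2$. Outside a set of measure $\lesssim(\beta^{-3}K^{-1/d}+e^{-c\beta D})V$, every point $z$ has the following properties.
\begin{enumerate}
\item[\rm(i)] If $T,T'\in\T(z)$ and $I_{T'}\subset I_T$, then $\sup_{I_{T'}}|\G_T'-\G_{T'}'|\le K|\G_T'(z_1)-\G_{T'}'(z_1)|$.
\item[\rm(ii)] If $g\subset\T(z)$ and the set of slopes $\{\G_T'(z_1):T\in g\}$ has diameter $\theta$, then this set lies within distance $3\eta\beta^{-2d}K\theta$ of a set of at most $D$ numbers.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $T_0$ we remove some columns of $T_0^w$.

The pair $T_0$, $T\in\T[T_0]$ can violate (i) only if $T$ is bent. For $I\in\mathcal I$, choose a maximal set of tubes $T^*\in\T[T_0]$ over $I$ with disjoint sets $A(T^*)$. There are at most $1/\beta$ of them. By \eqref{witness}, each $T\in\T[T_0]$ over $I$ satisfies $\sup_I|\Delta_T'-\Delta_{T^*}'|\le\eta(\sigma_T+\sigma_{T^*})$ for some $T^*$. So $|\Delta_T'(z_1)|<\sigma_T/K$ implies $|\Delta_{T^*}'(z_1)|\lesssim\sigma_{T^*}/K$. By \eqref{MR} and \eqref{bent}, such columns $z_1$ have measure $\lesssim\beta^{-3}K^{-1/d}|I_{T_0}|$.

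Next go through $\T[T_0]$ in order, and select $T^*$ if $A'(T^*)$ is disjoint from the sets $A'$ of the tubes selected before it. Then $\sum_{I_{T^*}\subset J}|I_{T^*}|\le2|J|/\beta$ for every dyadic $J$. By the John--Nirenberg inequality, $\sum1_{I_{T^*}}\le D-1$ outside a set of columns of measure $\lesssim e^{-c\beta D}|I_{T_0}|$. Every $T\in\T[T_0]$ has a selected $T^*$ with $I_{T^*}\supset I_T$ and $A'(T)\cap A'(T^*)\neq\emptyset$. By \eqref{size}, $\sigma_{T^*}\le2\beta^{-2d}\sigma_T$. So \eqref{witness} gives $|\G_T'-\G_{T^*}'|\le3\eta\beta^{-2d}\sigma_T$ on $I_T$. To get (ii), let $T_0$ be the first tube of $g$, and note that $\sigma_T\le K\theta$ by (i).
\end{proof}

\section{a key vector valued estimate}

The aim of this section is Lemma \ref{key}. It says that the waves carried by many wide tubes through a point are almost never in phase. We first need an inequality for one step. With $\gamma=0$ it would be the Hausdorff--Young inequality. As in \cite{OAI}, what matters is that the exponent improves while the constant stays essentially one.

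\begin{lemma}\label{HY}
Let $D$ be large, $(\log D)^{10}\le p\le D$ and $K\ge D^3$. Put $\gamma=1/\log D$, and define $q$ by $p/q=p-1-\gamma$. Let $J$ be an interval, and let $\theta_c$ be at most $D$ real numbers with $|\theta_c-\theta_{c'}||J|\ge K^2$ for $c\ne c'$. If the functions $v_c\in L^2(\R)$ have Fourier support in $\{|\xi|\ge1/K\}$, then
\[
\fint_J\Big\|\sum_cv_c(\cdot-\theta_cs)\Big\|_2^p\,ds\le(1+K^{-1/2})\Big(\sum_c\|v_c\|_2^q\Big)^{p/q}.
\]
\end{lemma}

\begin{proof}
Since $q\le2\le p$, Plancherel's theorem and two applications of Minkowski's inequality reduce the lemma to a scalar statement. Let $z_c(s)$ be unimodular multiples of $e^{i\theta_cs}$, where now $|\theta_c-\theta_{c'}||J|\ge K$. Let $a_c>0$ with $\sum a_c=1$, and put $\kappa=|\sum a_cz_c|$. We must show that
\begin{equation}\label{scalar}
\fint_J\kappa^p\le(1+K^{-1/2})\Big(\sum a_c^q\Big)^{p/q}.
\end{equation}
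Put $\ell=\log D$ and $h=\sum a_c\log(1/a_c)\le\ell$. Since $(q-1)p/q=1+\gamma$, Jensen's inequality gives
\begin{equation}\label{jensen}
\Big(\sum a_c^q\Big)^{p/q}\ge e^{-(1+\gamma)h}\ge e^{-1-h}.
\end{equation}
Let $a_1=1-\delta$ be the largest coefficient.

\emph{Case 1: $\delta\le1/(16p)$.} Put $b_c=a_c/a_1$ and $\zeta=\sum_{c\ne1}b_cz_c\bar z_1$, so that $|\zeta|\le\sum_{c\ne1} b_c\le1/(8p)$. Then $|1+\zeta|^p\le1+p\operatorname{Re}\zeta+2p^2|\zeta|^2$. The average of the right side is at most $1+2p^2\sum_{c\ne1} b_c^2+O(1/K)$. For large $p$ we have $b_c^{2-q}\le1/(4p)$. So this average is at most
\[
1+\frac p2\sum_{c\ne1}b_c^q+O(1/K)\le\Big(1+\sum_{c\ne1}b_c^q\Big)^{p/q}+O(1/K),
\]
which gives \eqref{scalar}.

\emph{Case 2: $1/(16p)\le\delta\le\ell^{-2}$.} Here $h\le\delta\log(eD/\delta)$, so the first bound in \eqref{jensen} tends to $1$ as $D\to\infty$. On the other hand, $0\le1-\kappa^2\le4\delta$ and $\fint_J(1-\kappa^2)\ge\delta-O(1/K)$. So $1-\kappa^2\ge\delta/2$ on at least a tenth of $J$, and there $\kappa^p\le e^{-1/64}$. This proves \eqref{scalar}.

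\emph{Case 3: $\delta\ge\ell^{-2}$.} Let $E=\{s\in J:\kappa\ge1-3\ell/p\}$. Off $E$ we have $\kappa^p\le D^{-3}$. By \eqref{jensen}, it suffices to show that $|E|\lesssim\ell^{-2}e^{-h}|J|$.

Regard the $a_c$ as masses. Let $\mathcal C=\{c:a_c\le e^{1-h}\}$ have mass $\mu$. If $h\le1$, then $\mu=1$. Otherwise $h\le h-1+\mu\log(D/\mu)$. In both cases $\mu\ge1/(2\ell)$. Let $\rho\ge0$ be the least number such that, for some $c_0$, the set $\mathcal C'=\{c\in\mathcal C:|\theta_c-\theta_{c_0}|\le\rho\}$ has mass $\mu'\ge\mu/2$. The pairs $c\ne c'$ with $|\theta_c-\theta_{c'}|\ge\rho$ have product mass at least $\mu/2$ if $\rho>0$, and at least $\delta$ if $\rho=0$. Either way this mass is at least $\ell^{-2}$. On $E$,
\[
\sum_{c,c'}a_ca_{c'}|z_c-z_{c'}|^2=2(1-\kappa^2)\le12\ell^{-9}.
\]
By Chebyshev's inequality and Fubini's theorem, one of these pairs, say $(c',c'')$, satisfies $|z_{c'}-z_{c''}|\le\ell^{-3}$ on at least half of $E$. Put $k=\lfloor\ell^3/10\rfloor$ and
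\[
Y=\sum_{c\in\mathcal C'}a_cz_c\sum_{j=0}^{k-1}(z_{c'}\bar z_{c''})^{3j}.
\]
On that half of $E$ we have $|Y|\ge(\mu'-(1-\kappa))k/2\ge\mu'k/4$. The frequencies $\theta_c+3j(\theta_{c'}-\theta_{c''})$ of $Y$ are $K/|J|$-separated, because those of $\mathcal C'$ have diameter at most $2|\theta_{c'}-\theta_{c''}|$. There are at most $D^2$ of them. Hence $\fint_J|Y|^2\le2k\mu'e^{1-h}$, and
\[
|E|/|J|\lesssim e^{-h}/(k\mu')\lesssim\ell^{-2}e^{-h}.\qedhere
\]
\end{proof}

Now let $\la$ be small, and let $\beta$ be as in Section 3 with $1/\beta\lessapprox1$. Put
\begin{equation}\label{param}
D=\lceil L^2/\beta\rceil,\qquad K=\lceil\la^{-2000d}\rceil,\qquad m=D^5,\qquad W=2^{10dm}.
\end{equation}
Note that $\log W\lessapprox1$. An \emph{$r$-packet} is a sum of at most $r$ functions $y\mapsto c\,\psi(h-y)$, where $|c|\le1$ and the intervals $[h-1,h+1]$ are disjoint and lie in $[-W/2,W/2]$.

\begin{lemma}\label{key}
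Let $\T$ be $(W,\beta)$-admissible. For $T\in\T$ and $s\in I_T$, let $a_T(s,\cdot)$ be an $r$-packet depending measurably on $s$, and let $a_T(s,\cdot)=0$ for $s\notin I_T$. Put
\[
G(s,y)=\sum_Ta_T(s,y-\G_T(s)),\qquad\Theta=r\sum_T|I_T|.
\]
\begin{enumerate}
\item[\rm(i)] $\|G\|_2^2\lessapprox\Theta$.
\item[\rm(ii)] If each $a_T(s,\cdot)$ is constant in $s$ on each of $K$ equal subintervals of $I_T$, then
\[
\int_F|G|\lessapprox e^{-L^{1/4}}(|F|\Theta)^{1/2}+\la^{-1/2}|F|+\la^{10}\Theta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use $\T(z)$, $N$ and $V$ from Section 3, with $w=W$. Thus $\|N\|_2^2\lessapprox V$ and $\Theta=rV/W$. On the vertical segment $\omega_z=\{z_1\}\times[z_2-W/2,z_2+W/2]$, only the tubes in $\T(z)$ contribute to $G$. So $\int_{\omega_z}|G|^2\lesssim rN(z)^2$. Integrating in $z$ gives (i).

\emph{Step 1: reduction of (ii) to a moment bound.} Let $\Pi$ be the Fourier projection onto $\{1/K\le|\xi|\le K\}$. A packet, its derivative and its compactly supported primitive all have $L^2$ norm $\lesssim r^{1/2}$. So $\Pi$ changes a packet by $O(r^{1/2}/K)$ in $L^2$. Let $p=L^{1/2}$, $\gamma=1/\log D$ and $\alpha=p-2-\gamma$. For nonempty $g\subset\T$ put
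\[
S_g(s)=r^{-1/2}\sum_{T\in g}\Pi a_T(s,\cdot-\G_T(s))\in L^2(\R),\qquad\mathcal E_g(s)=\frac{\|S_g(s)\|_2^p}{|g|^\alpha}.
\]
We will find a set $Z$ such that
\begin{equation}\label{moment}
\int_ZN\le\la^{100}V,\qquad\int_{\{1\le N\le\la^{-10}\}\setminus Z}\mathcal E_{\T(z)}(z_1)\,dz\le C^pV.
\end{equation}

Assume this for the moment. Let $\phi(z)$ be the length of $F\cap\omega_z$, so that $\int\phi=W|F|$. Write $S(z)=\|S_{\T(z)}(z_1)\|_2\lesssim N(z)$. Then
\[
\int_F|G|\lesssim\frac1W\int\min\Big\{rN,\ \phi N,\ (r\phi)^{1/2}(S+N/K)\Big\}\,dz.
\]
On $Z\cup\{N>\la^{-10}\}$ the first entry contributes $\lessapprox\la^{10}\Theta$. On $\{N\le\la^{-1/2}\}$ the second contributes at most $\la^{-1/2}|F|$. Put $A=e^{L^{1/4}}$. At each remaining point, either $S\le N/A$, or
\[
N^2\le\la^{\gamma/2}N^{2+\gamma}\le\la^{\gamma/2}A^p\,\mathcal E_{\T(z)}(z_1).
\]
For small $\la$ we have $\la^{\gamma/2}(CA)^p\le A^{-2}$, because $\log D\lesssim\log L$. So the integral of $S^2$ over the remaining points is $\lessapprox A^{-2}V$. The Cauchy--Schwarz inequality now gives (ii).

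\emph{Step 2: clusters.} For $T,T'\in\T(z)$ put
\[
\varrho_z(T,T')=\max_{1\le j\le d}|\G_T^{(j)}(z_1)-\G_{T'}^{(j)}(z_1)|^{1/j}.
\]
By \eqref{angle} this is a metric on $\T(z)$. Let $M\in[K^{4D^2+4},2K^{4D^2+4}]$ be a number to be chosen. Since $D\ge L^2$,
\begin{equation}\label{M}
(100M)^{D^2+2}\le2^{m/2}.
\end{equation}
A nonempty set $g\subset\T(z)$ is a \emph{cluster} at $z$ if $\varrho_z(T,T')>M\diam g$ for all $T\in g$ and $T'\in\T(z)\setminus g$. Singletons and $\T(z)$ are clusters, and any two clusters are nested or disjoint. So there are at most $N(z)$ clusters with more than one element. Each of them is partitioned by its maximal proper subclusters, which we call its \emph{children}.

Let $Z$ be the set of points $z$ at which one of the following holds.
\begin{enumerate}
\item[(a)] One of the conclusions of Lemma \ref{generic} fails.
\item[(b)] For some $T$, we have $|z_2-\G_T(z_1)|\le2W$, and $z_1$ is within $K^{-2}|I_T|$ of one of the $K+1$ division points of $I_T$.
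\item[(c)] For some $T$, we have $z_1\in I_T$ and $\big||z_2-\G_T(z_1)|-W\big|\le W/K$.
\item[(d)] $N(z)>K^{1/10}$, or there are nonzero distances $\varrho,\varrho'$ in $\T(z)$ such that $M\varrho$ or $M\varrho/\varrho'$ is within a factor $1+1/K$ of a power of two.
\end{enumerate}
For fixed $z$ and uniformly random $M$, the last event has probability $O(N(z)^4/K)$. So we can fix $M$ such that $|Z|\le K^{-1/(6d)}V$. The first bound in \eqref{moment} then follows from the Cauchy--Schwarz inequality.

Let $z\notin Z$, and let $\Delta=\G_T-\G_{T'}$ for distinct $T,T'\in\T(z)$. Put $\vartheta=|\Delta'(z_1)|$. By \eqref{angle} and Lemma \ref{generic}(i), both tubes have length at least $W/(K\vartheta)$. By \eqref{MR}, $|\Delta^{(j)}(z_1)|\lesssim K\vartheta(K\vartheta/W)^{j-1}$. Hence, for $|\tau|\le W^{1/2}/\vartheta$,
\begin{equation}\label{linear}
|\Delta'(z_1+\tau)-\Delta'(z_1)|\le W^{-1/3}\vartheta,\qquad\max_j|\Delta^{(j)}(z_1+\tau)|^{1/j}=|\Delta'(z_1+\tau)|.
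\end{equation}
In particular, $\varrho_z$ is just the difference of slopes.

Let $g$ be a cluster at $z\notin Z$ with diameter $\theta>0$. We claim that
\begin{equation}\label{children}
g\text{ has at most }D\text{ children, at mutual distances at least }2^{-m}\theta.
\end{equation}
By Lemma \ref{generic}(ii), the slopes of $g$ lie within $2^{-2m}\theta$ of at most $D$ numbers. For some $\rho=(100M)^{-j}\theta$ with $1\le j\le D^2$, no distance between these numbers lies in $(\rho/(100M),\rho)$. By \eqref{M}, $g$ therefore splits into at most $D$ sets of diameter at most $\rho/(50M)$, at mutual distances at least $\rho/2\ge2^{-m}\theta$. These sets are proper subclusters of $g$, so every child is a union of them. This proves \eqref{children}.

\emph{Step 3: clusters persist under sliding.} The \emph{label} of a cluster $g$ of diameter $\theta>0$ consists of the set $g$, its partition into children, and the integer $k$ with $2^k\le M\theta<2^{k+1}$. Given a label, let $T_g$ be the first tube of $g$, and put
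\[
\ell=2^{2m-k},\qquad z^\tau=\big(z_1+\tau,\ z_2+\G_{T_g}(z_1+\tau)-\G_{T_g}(z_1)\big).
\]
Then $\ell\theta\ge2^{3m/2}$ and $4K^2M\ell\theta\le2^{3m}$. We claim that a label which occurs at $z\notin Z$ also occurs at $z^\tau$, for $0\le\tau\le\ell$.

Since $|I_{T_g}|\ge W/(K\theta)>K^2\ell$, condition (b) shows that $T_g\in\T(z^\tau)$. Let $z'$ be either $z$ or $z^\tau$. Suppose that $T\in\T(z')$ is another tube with $\varrho_{z'}(T,T_g)\le4M\theta$. By Taylor's formula,
\[
\|\G_T-\G_{T_g}\|_J\lesssim2^{3dm}=W^{3/10}
\]
for every interval $J\ni z_1'$ of length at most $K^2\ell$. By \eqref{angle}, it follows that $|I_T|>K^2\ell$. By (b) and (c), $T$ then belongs to both $\T(z)$ and $\T(z^\tau)$.

The same bound shows that \eqref{linear} applies on $[0,\ell]$ to any two such tubes, $T_g$ included. So their distance changes by a factor $1+O(W^{-1/3})$ between $z$ and $z^\tau$. Only such tubes matter in deciding which subsets of $g$ are clusters. By (d), none of these decisions changes, and neither does $k$. The claim follows.

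\emph{Step 4: the inequality for one cluster.} For a label with $|g|\le\la^{-10}$, put
\[
\Psi=\mathcal E_g-\sum_{c\text{ a child of }g}\mathcal E_c.
\]
For $h\subset g$ we have $\mathcal E_h\le C^p|h|^3$, so $|\Psi|\le\la^{-31}$. We claim that if the label occurs at $z\notin Z$, then
\begin{equation}\label{node}
\fint_0^\ell\Psi(z_1+\tau)\,d\tau\le DK^{-1/3}.
\end{equation}

Let $h$ be a union of at least two children. Choose the slope at $z_1$ of one tube from each of them, and let $\theta_h\ge2^{-m}\theta$ be the diameter of these slopes. Each child in $h$ has diameter at most $\theta_h/M$. There is $\rho\in[K^{-4D^2}\theta_h,\theta_h]$ such that no difference of the chosen slopes lies in $(K^{-4}\rho,\rho)$. This splits $h$ into at least two and at most $D$ sets $h_i$, each a union of children. The slopes in $h_i$ lie within $2K^{-4}\rho$ of a number $\theta_i$, and the $\theta_i$ are $\rho$-separated.

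Since $\ell\ge K^2/\rho$, we can divide $[z_1,z_1+\ell]$ into intervals $J$ of length between $K^2/\rho$ and $2K^2/\rho$. By (b), the packets are constant there. By \eqref{linear}, for $T\in h_i$ the function $\G_T(s)-\theta_is$ equals, on $J$, a constant plus a function independent of $T$ and $i$, up to an error $O(K^{-2})$. A translation by $O(K^{-2})$ changes a vector in the range of $\Pi$ by $O(1/K)$ times its norm. So, after a common translation depending on $s$,
\[
S_{h_i}(s)=v_i(\cdot-\theta_is)+O(|h_i|/K)\qquad(s\in J),
\]
with $v_i$ fixed in the range of $\Pi$. Such errors change $\mathcal E_h$ and $\sum\mathcal E_{h_i}$ by at most $\la^{-32}/K$. Since $\alpha=p/q-1$, H\"older's inequality gives
\[
\Big(\sum_i\|v_i\|_2^q\Big)^{p/q}\le|h|^\alpha\sum_i\frac{\|v_i\|_2^p}{|h_i|^\alpha}.
\]
Lemma \ref{HY} now shows that the average of $\mathcal E_h-\sum_i\mathcal E_{h_i}$ over each $J$, and hence over $[z_1,z_1+\ell]$, is at most $K^{-1/3}$. Start with $h=g$ and keep splitting until the children are reached. This takes fewer than $D$ splittings, and \eqref{node} follows.

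\emph{Step 5: telescoping.} For a label with $|g|\le\la^{-10}$, let $\Omega$ be the set of points outside $Z$ at which it occurs, and let $\Omega'$ be the set of points of $Z$ at which it occurs. The map $z\mapsto z^\tau$ preserves measure, and by Step 3 it sends $\Omega$ into $\Omega\cup\Omega'$. Therefore
\[
\int_\Omega\Psi(z_1)\,dz\le\int_\Omega\fint_0^\ell\Psi(z_1+\tau)\,d\tau\,dz+2\la^{-31}|\Omega'|\le DK^{-1/3}|\Omega|+2\la^{-31}|\Omega'|.
\]
Sum over these labels. At most $N(z)$ of them occur at $z$, so the right sides add up to $O(V)$. At a point $z\notin Z$, the integrands on the left add up to
\[
\sum_g\mathcal E_g(z_1)-\sum_{T\in\T(z)}\mathcal E_{\{T\}}(z_1),
\]
where $g$ runs over the clusters that are maximal among those with at most $\la^{-10}$ elements. The first sum is nonnegative, and it equals $\mathcal E_{\T(z)}(z_1)$ when $1\le N(z)\le\la^{-10}$. The second sum is at most $C^pN(z)$. This proves \eqref{moment}.
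\end{proof}

\section{the proof of the main theorem}

By \eqref{fixed}, any kernel in $L^1([-1,1])$ gives a bounded operator. For Schwartz functions the principal value exists at every point. By Fatou's lemma, it is therefore enough to prove uniform bounds for the integral over $\delta<|t|<a$ with $\delta=2^{-k_1}a$. We call this operator $H$.

We first deduce (i) from (ii). Let $\Phi,\widetilde\Phi$ be Schwartz functions on $\R$. Assume that the Fourier transform of $\Phi$ is supported in $\pm[1,1.01]$, and that the Fourier transform of $\widetilde\Phi$ equals $1$ on $\pm[0.99,1.03]$ and vanishes outside $\pm[0.98,1.04]$. Let $\Phi_j,\widetilde\Phi_j$ denote convolution with their $L^1$-normalized dyadic dilates, and let $C_Ag(y)=g(y+A(y))$. By \cite[Theorem 1.1]{DGTZ},
\[
\Big\|\sum_{j\in\mathbb Z}(1-\widetilde\Phi_j)C_A\Phi_jg\Big\|_2\lesssim\|A\|_{\rm Lip}\|g\|_2\qquad\text{if }\|A\|_{\rm Lip}\le1/100.
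\]
Apply this on each vertical line with $A(y)=-P_{(x_1,y)}(t)$, for which $\|A\|_{\rm Lip}\le|t|/2$. Integrating against $dt/|t|$ shows that $\sum_j(1-\widetilde\Phi_j)H\Phi_j$ is bounded on $L^2$. By (ii) and orthogonality, so is $\sum_j\widetilde\Phi_jH\Phi_j$. Condition \eqref{lip} is invariant under dilations of $x_2$, and the identity is a finite sum of dilates of operators of the form $\sum_j\Phi_j$. This proves (i).

By the same invariance, (ii) follows from
\begin{equation}\label{band}
\|H(\psi*_2f_0)\|_p\lesssim_p\|f_0\|_p\qquad(2\le p<\infty).
\end{equation}

Next we pass to a dyadic operator, following \cite{Pet}. Let $h_I$ be $-1$ on the left half of $I$ and $1$ on the right half. Let $\chi_I$ be $1$ on the two outer quarters of $I$ and $-1$ on the two inner quarters. For a function $g$ on $\R$, and with $I=I_k(s)$, put
\[
D_kg(s)=\chi_I(s)\fint_Ig\,h_I.
\]
Define
\[
\mathcal Hf(x)=\sum_{0\le k<k_1}D_k\big[f(\cdot,\G_x(\cdot))\big](x_1).
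\]
The function $\kappa(t)=\int\chi_{[0,1)}(v)h_{[0,1)}(v-t)\,dv$ is odd, bounded and supported in $[-1,1]$, and $\int_0^1\kappa=1/8$. Average $\sum_kD_k$ over translations of the grid, and integrate against $d\rho/\rho$ over the length $\rho\in[a/2,a]$ of generation $0$. The result is convolution with
\[
\int_\delta^a\kappa(t/\rho)\,\frac{d\rho}{\rho^2}=\frac1t\int_{|t|/a}^{|t|/\delta}\kappa(v)\,dv.
\]
This differs from $(8t)^{-1}1_{\{\delta<|t|<a\}}$ by a kernel of bounded $L^1$ norm supported in $[-a,a]$. So it suffices to prove \eqref{band} for $\mathcal H$.

We return to the notation $f=\psi*_2f_0$, $|f_0|\le1_F$, and state three lemmas.

\begin{lemma}\label{point}
Let $B\ge1$ and $0<\nu\le1/2$. Outside a set of measure $\lesssim_B\nu^B|F|$,
\[
|\mathcal Hf|\lesssim_BX^*\log\frac1{\nu X^*}.
\]
\end{lemma}

Call a finite family $\mathcal R$ of tubes a \emph{$(\la,\beta)$-family} if its tubes are $\beta$-popular, have length at most $\eps=2^{-\la^{-1/2}}$, and satisfy
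\begin{equation}\label{family}
|X_{I_R}(\G_R)|\ge\la/2,\qquad\sup_{I_{R'}}|\G_R-\G_{R'}|>100/\beta\quad\text{whenever }R\ne R',\ I_{R'}\subset I_R.
\end{equation}

\begin{lemma}\label{extract}
For every $B\ge1$ there is $b\ge1$ such that the following holds for all sufficiently small $\la$, with $\beta=L^{-b}$. If $|\{X^*>\la\}|\ge\la^{-2}L^{-B}|F|$, then there is a $(\la,\beta)$-family of total length at least $\beta^2\la^{-2}|F|$.
\end{lemma}

\begin{lemma}\label{count}
Let $b\ge1$ and $\beta=L^{-b}$. If $\la$ is sufficiently small in terms of $b$ and $d$, then every $(\la,\beta)$-family has total length less than $\beta^2\la^{-2}|F|$.
\end{lemma}

Assume these lemmas. Lemmas \ref{extract} and \ref{count}, together with Lemma \ref{cover}(i), show that for every $B$,
\begin{equation}\label{gain}
|\{X^*>\la\}|\lesssim_B\la^{-2}\log^{-B}(2+1/\la)\,|F|.
\end{equation}
Apply Lemma \ref{point} with $\nu=\min\{\la,1/\la,1/2\}$, and consider points outside its exceptional set. If $\la$ is large, then $|\mathcal Hf|\le\la$ there, because $X^*\le1$. Otherwise $|\mathcal Hf|>\la$ implies $X^*\gtrsim\la/\log(2+1/\la)$. By \eqref{gain}, for every $B$ and every $\la>0$,
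\[
|\{|\mathcal Hf|>\la\}|\lesssim_B\la^{-2}(1+|\log\la|)^{-8}(1+\la)^{-B}|F|.
\]
This gives restricted weak type $(p,p)$ for all $2\le p<\infty$. Interpolation yields \eqref{band} for $p>2$.

For $p=2$ we conclude as in \cite{OAI}. Integrating the distribution function gives
\[
\int_E|\mathcal Hf|\lesssim\big(1+\big|\log(|E|/|F|)\big|\big)^{-3}(|E||F|)^{1/2}.
\]
Let $f_0,g$ now be simple functions. Split $f_0$ over the sets $F_i=\{2^{i-1}<|f_0|\le2^i\}$, and let $A_k$ be the sum of $2^i|F_i|^{1/2}$ over those $i$ with $2^k\le|F_i|<2^{k+1}$. Each such sum is comparable to its largest term, so $\sum A_k^2\lesssim\|f_0\|_2^2$. Define $B_l$ from $g$ in the same way. Then
\[
|\langle\mathcal H(\psi*_2f_0),g\rangle|\lesssim\sum_{k,l}(1+|k-l|)^{-3}A_kB_l\lesssim\|f_0\|_2\|g\|_2.
\]
This proves \eqref{band}, and with it Theorem \ref{main}.

\section{Proof of Lemma \ref{point}}

We start with a fact about one curve. Let $|g|\le1$ on a dyadic interval $I$, and let $g_k(s)=\fint_{I_k(s)}g$ for $I_k(s)\subset I$. Let $0<\mu\lesssim1$ and $\Lambda\ge1$. We claim that outside a subset of $I$ of measure $\lesssim\mu^{-2}e^{-c\Lambda}|I|$,
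\begin{equation}\label{JN}
\Big|\sum_{j\le k<j'}D_kg(s)\Big|\le\Lambda\mu\qquad\text{whenever }\max_{j\le k\le j'}|g_k(s)|\le\mu.
\end{equation}

The functions $D_kg$ are martingale differences, and $|D_kg|=|g_{k+1}-g_k|$ is already known at time $k$. Let $\rho_1$ be the first time at which $|g_k|\le\mu$. Let $\tau_i$ be the first time after $\rho_i$ at which $|g_k|>2\mu$ or $|g_k-g_{k-1}|>2\mu$. Let $\rho_{i+1}$ be the first time $k\ge\tau_i$ at which $|g_k|\le\mu$. By orthogonality, $\sum_i|\{\rho_i<\infty\}|\lesssim\mu^{-2}|I|$.

Run the martingale $g_k$ from $\rho_i$ to $\tau_i$, but stop one step earlier if the last jump exceeds $2\mu$. The stopped martingale is bounded by $4\mu$. So the corresponding sum of the $D_kg$ has dyadic BMO norm $O(\mu)$. Every range $[j,j']$ as in \eqref{JN} lies in one of these runs. The claim now follows from the John--Nirenberg inequality for the maximal function of a martingale.

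For $\mu=2^{-1},2^{-2},\dots$ put $K_\mu=(\mu\nu)^{-A}$, where $A$ is large in terms of $B$ and $d$. Let $\sigma_\mu(x)$ be the first $k\in[0,k_1]$ with $|I_k(x_1)|\le1/K_\mu$ and $|X_k(x)|>\mu$, or $\infty$ if there is none. Apply Lemma \ref{cover} to the set $\{\sigma_\mu<\infty\}$, with $K=K_\mu$ and $I_x=I_{\sigma_\mu(x)}(x_1)$. The uncovered set has measure $\lesssim\mu\nu^B|F|$, and the tubes have total length $\lesssim K_\mu\mu^{-2}|F|$.

For each of these tubes $T$ and each $|h|\le3K_\mu$, apply \eqref{JN} to $g(s)=f(s,\G_T(s)+h)$, with $3\mu$ in place of $\mu$ and with $\Lambda=C\log K_\mu$. If $C$ is large, the exceptional points $(s,\G_T(s)+h)$ have total measure $\lesssim\mu\nu^B|F|$. Remove these points and the uncovered set, for every $\mu$, and let $x$ be a remaining point.

For $0\le k\le k_1$, let $\mu(k)$ be the largest $\mu$ with $\sigma_\mu(x)\le k$, and let $\mu(k)=0$ if there is none. This function is nondecreasing and is at most $X^*(x)$. Its level sets divide the indices into blocks.

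On the block $\mu(k)=0$ we have $|X_k(x)|\lesssim\min\{X^*(x),2^{-k/A}/\nu\}$. So this block contributes $\lesssim X^*\log(1/(\nu X^*))$ to $\mathcal Hf(x)$.

On the block $\mu(k)=\mu>0$ we have $k\ge\sigma_\mu$ and $|X_k(x)|\le2\mu$. A term that passes from this block to the next is at most $4\mu(k+1)$, and all such terms add up to $O(X^*)$. For the other terms, let $x\in E_T$, and let $g$ correspond to $h=x_2-\G_T(x_1)$. By \eqref{follow} and \eqref{mono},
\[
|f(s,\G_x(s))-g(s)|\le K_\mu2^{\sigma_\mu-k}\qquad\text{for }s\in I_k(x_1),\ k\ge\sigma_\mu.
\]
Bound each of the first $\lceil\log_2(K_\mu/\mu)\rceil$ terms of the block by $4\mu$. On the rest of the block, $|g_k(x_1)|\le3\mu$, and replacing $f(\cdot,\G_x(\cdot))$ by $g$ costs $O(\mu)$ in total. By \eqref{JN}, these terms contribute $O(\mu\log K_\mu)$. Summing over $\mu\le X^*(x)$ proves the lemma.

\section{Proof of Lemma \ref{extract}}

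The tubes given by Lemma \ref{cover} need not be popular, since the points of $E_T$ may follow $T$ only on much shorter intervals. We will find subtubes that are popular and still have large averages.

By \eqref{fixed}, each generation contributes $O(\la^{-1}|F|)$ to the measure of $\{X^*>\la\}$. Only $O(\la^{-1/2})$ generations have length greater than $\eps$. So there is a set $E$ with $|E|\ge\frac12\la^{-2}L^{-B}|F|$ on which we can choose $I_x$ with $|I_x|\le\eps$ and $|X_{I_x}(\G_x)|>\la$. Apply Lemma \ref{cover} with $\mu=\la$ and $K=K_0=L^{4d(B+1)}$. The sets $E_T$ cover at least half of $E$, and $\sum|I_T|\le K_0|E|$.

For dyadic $J\subset I_T$ put
\[
b_T(J)=|J|^{-1}\,\big|\{x\in E_T:x_1\in J\subset I_x\}\big|.
\]
The vertical sections of $E_T$ have length at most $6K_0$. By \eqref{follow} and \eqref{par}, for $0<\tau\le1$ we have
\begin{equation}\label{pop}
\begin{gathered}
\text{if }b_T(J)\ge\tau,\quad\|\G-\G_T\|_J\le K_0\quad\text{and}\quad\sup_J|\G-\G_T|\le4K_0,\\
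\text{then }(J,\G)\text{ is }\tau/(6K_0)\text{-popular}.
\end{gathered}
\end{equation}
We now discard three sets of points, each of measure at most $|E|/10$.

\emph{First discard.} Let $\tau_0=1/(20K_0)$, and let $\mathcal P_T$ be the set of maximal intervals $I\subset I_T$ of generation at most $k_1$ with $b_T(I)\ge\tau_0$. Discard $x\in E_T$ if $I_x$ lies in no member of $\mathcal P_T$. Over $I\in\mathcal P_T$, such points are counted by $b_T$ of the parent of $I$, so they have measure at most $2\tau_0|I|$. The rest of $I_T$ consists of intervals of generation $k_1$ with $b_T<\tau_0$. So we have discarded at most $2\tau_0\sum|I_T|\le|E|/10$.

\emph{Second discard.} The tubes $(I,\G_T)$ with $I\in\mathcal P_T$ are $\beta_0$-popular, where $\beta_0=\tau_0/(6K_0)$. The sets that define the numbers $b_T(I)$ are disjoint, have measure at least $\tau_0|I|$, and lie in $(I,\G_T)^{3K_0}$. So Lemma \ref{split} applies to these tubes with $w=1/\beta_0$ and $\Lambda\lessapprox1$. Put
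\[
\phi_T(s)=\big|\{y:(s,y)\in F,\ |y-\G_T(s)|\le5K_0\}\big|.
\]
By Lemma \ref{overlap} and the Cauchy--Schwarz inequality,
\[
\sum_T\sum_{I\in\mathcal P_T}\int_I\phi_T\lessapprox(|F||E|)^{1/2}\lessapprox\la|E|.
\]
Discard $x\in E_T$ with $x_1\in I\in\mathcal P_T$ if $\fint_J\phi_T>A\la$ for some dyadic $J$ with $x_1\in J\subset I$. By the weak $(1,1)$ inequality, a suitable $A$ with $1\le A\lessapprox1$ makes this set have measure at most $|E|/10$.

\emph{Third discard.} Let $M\lessapprox1$ be a power of two that is much larger than $K_0A$. Fix $T$ and $I\in\mathcal P_T$ with $\fint_I\phi_T\le A\la$. For $J\subset I$ consider the function
\[
Y_J(h)=X_J(\G_T+h),\qquad|h|\le4K_0.
\]
These functions form a martingale with values in the Sobolev space $H^1$ of this interval, and
\[
\|Y_J\|_\infty\lesssim\|Y_J\|_{H^1}\lesssim\fint_J\phi_T.
\]
Stop the martingale when $\fint_J\phi_T$ first exceeds $MA\la$. It is then bounded by $CMA\la$ in $H^1$.

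Define \emph{jump intervals} for the stopped martingale as follows. The interval $I$ is one. Inside a jump interval $S$, the maximal intervals $J$ with $\|Y_J-Y_S\|_\infty>\la/16$ are jump intervals. By orthogonality in $H^1$, the jump intervals have total length $\lesssim(MA)^2|I|$. Let $\mathcal J$ consist of the subintervals of $I$ of generation $k_1$, together with those $J\subset I$ that strictly contain a jump interval of length at least $|J|/M$. Then $\sum_{J\in\mathcal J}|J|\lessapprox|I|$.

For a remaining $x\in E_T$ with $I_x\subset I$, let $J_x$ be the largest member of $\mathcal J$ with $x_1\in J_x\subset I_x$. Discard $x$ if $b_T(J_x)<\tau_1$. Over $I$ this removes at most $\tau_1\sum_{\mathcal J}|J|$. So a suitable $\tau_1\le1$ with $1/\tau_1\lessapprox1$ makes the total at most $|E|/10$.

\emph{The tubes.} The points that are left have measure at least $|E|/5$. Let $x$ be one of them. If $J_x=I_x$, put $R_x=(I_x,\G_x)$.

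Otherwise $I_x\notin\mathcal J$. Divide $I_x$ into $M$ equal intervals $J$. The martingale has not been stopped on them, because $\fint_{I_x}\phi_T\le A\la$. So $\|Y_J-Y_{I_x}\|_\infty\le\la/8$. On each $J$, the function $\G_x-\G_T$ is within $K_0/M$ of a constant $h_J$ with $|h_J|\le4K_0$. Also $|\partial_2f(s,\G_T(s)+h)|\lesssim\phi_T(s)$ for $|h|\le4K_0$. Therefore
\[
\Big|X_{I_x}(\G_x)-\frac1M\sum_JY_J(h_J)\Big|\le\frac{CK_0A\la}M\le\frac\la8.
\]
It follows that $\|Y_{I_x}\|_\infty\ge3\la/4$. By the maximality of $J_x$, there is no jump interval $J'$ with $J_x\subset J'\subsetneq I_x$. Hence $|Y_{J_x}(h)|\ge\la/2$ for some $|h|\le4K_0$. Put $R_x=(J_x,\G_T+h)$.

Choose $b\ge B+1$ such that $\beta=L^{-b}\le\tau_1/(8K_0)$. By \eqref{pop}, every $R_x$ is $\beta$-popular. It satisfies the first condition in \eqref{family}, and $x\in R_x^{7K_0}$. Choose finitely many of these tubes so that the sets $R_x^{8K_0}$ cover a set of measure at least $|E|/6$. Go through them in order of nonincreasing length, and keep a tube unless it violates the second condition in \eqref{family} with one already kept. The sets $R^{101/\beta}$ of the kept tubes cover the same set. So the kept tubes have total length $\gtrsim\beta|E|$, which exceeds $\beta^2\la^{-2}|F|$ for small $\la$.

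\section{Proof of Lemma \ref{count}}

Let $\mathcal R$ be a $(\la,\beta)$-family of total length $\Theta$. Suppose, for a contradiction, that
\begin{equation}\label{contra}
|F|\le\beta^{-2}\la^2\Theta.
\end{equation}
For suitable unimodular $c_R$, the function
\[
G(s,y)=\sum_{R\in\mathcal R}c_R1_{I_R}(s)\,\psi(\G_R(s)-y)
\]
satisfies
\begin{equation}\label{lower}
\int_F|G|\ge\Big|\int f_0G\Big|\ge\la\Theta/2.
\end{equation}
Put $\beta'=\beta/32$, and define $K$ and $W$ by \eqref{param} with $\beta'$ in place of $\beta$. Then $\eps\le W^{-2}$. We will regroup $G$ into sums to which Lemma \ref{key} applies.

\emph{Ranks.} Let $n=\log_2W\lessapprox1$. Let $\delta\le1$ be a power of two, comparable to a negative power of $L$, to be chosen below. Call an integer $r\in[2^j,2^{j+1})$, $0\le j<n$, \emph{special} if it is a multiple of $\max\{1,\delta2^j\}$. There are at most $n/\delta$ special integers. Put $g(r)=1/n$ if $r$ is a special power of two, $g(r)=\delta/n$ for the other special $r$, and $g(r)=0$ otherwise. Define
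\[
t(r)=1+\sum_{r'<r}g(r')\in[1,3],\qquad[Q]_I=\max\Big\{\frac\beta{10}\|Q\|_I,\ \frac{10}W\sup_I|Q|\Big\}.
\]

Go through $\mathcal R$ in order of nonincreasing length. Each tube $R$ receives a rank and is attached to a \emph{top}, which is a tube of $\mathcal R$. For each existing top $U$ with $I_U\supset I_R$, let $r(R,U)-1$ be the number of earlier tubes attached to $U$ whose intervals contain $I_R$. Call $U$ \emph{eligible} if
\[
[\G_R-\G_U]_{I_R}\le t(r(R,U)).
\]
Attach $R$ to an eligible top that maximizes $r(R,U)$, and let this maximum be the rank of $R$. If no top is eligible, then $R$ becomes a new top, attached to itself, with rank $1$.

The tubes attached to $U$ whose intervals contain a point $s$ have ranks $1,2,\dots,r_U(s)$, for some $r_U(s)\ge0$, and their intervals are nested. Any two of them satisfy $\|\G_R-\G_{R'}\|_{I_{R'}}\le60/\beta$ on the shorter interval $I_{R'}$. By \eqref{family}, their graphs therefore stay more than $2$ apart. They also lie within $0.3W$ of $\G_U$. So $r_U(s)<W$, and any $r$ of the corresponding terms of $G(s,\cdot)$ form an $r$-packet translated by $\G_U(s)$.

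\emph{Wide tubes.} For special $r$, let $\U_r$ be the family of tubes $(I_R,\G_U)$, where $R$ has rank $r$ and $U$ is its top. Since $\sum_U\int r_U=\Theta$,
\begin{equation}\label{budget}
r\sum_{T\in\U_r}|I_T|\le\Theta.
\end{equation}
By \eqref{par} these tubes are $\beta'$-popular. We claim that $\U_r$ satisfies the hypothesis of Lemma \ref{split}, for the parameters $(W,\beta')$, with
\begin{equation}\label{Lambda}
\Lambda\lesssim\beta^{-3d-1}g(r)^{-d-1}.
\end{equation}

Write $g=g(r)$ and $t=t(r)$. Fix $T_0\in\U_r$ and $s\in I_{T_0}$. It is enough to show that $O(\beta^{-3d}g^{-d-1})$ tubes $(I_R,\G_U)\in\U_r$ are close to $T_0$ and have $s\in A(R)$. Here $A(R)$ is defined with the parameter $\beta$. By \eqref{par}, all these tubes satisfy
\begin{equation}\label{ref}
\|\G_R-\G\|_{I_R}\le2/\beta,\qquad\text{where }\G=\G_{(s,\G_{T_0}(s))}.
\end{equation}
Sort them into $O(\beta^{-3d}/g)$ classes, in each of which $\G_U(s)$ varies by at most $gW/100$.

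Let $(I_R,\G_U)$ and $(I_{R'},\G_{U'})$ be in one class, with $R$ earlier than $R'$. Then $r(R',U)>r$. Since $R'$ has rank $r$, the top $U$ was not eligible for it. Hence
\[
[\G_{R'}-\G_U]_{I_{R'}}>t+g,\qquad\text{while}\qquad[\G_{R'}-\G_{U'}]_{I_{R'}}\le t.
\]
On $I_{R'}$ we have $|\G_U-\G_{U'}|\le gW/100+64/\beta\le gW/10$. So the first inequality must come from the first entry in the definition of $[\,\cdot\,]$:
\begin{equation}\label{direction}
\|\G_{R'}-\G_U\|_{I_{R'}}>10(t+g)/\beta.
\end{equation}
If $I_{R'}\ne I_R$, then \eqref{ref} and \eqref{mono} bound the left side by $2/\beta+\frac12(2+10t)/\beta\le10t/\beta$. This is impossible, so all the tubes of a class have the same interval $I$. By \eqref{direction}, their polynomials $\G_U$ are $10g/\beta$-separated in the seminorm $\|\cdot\|_I$. They lie within $32/\beta$ of $\G$, so there are $O(g^{-d})$ of them. This proves \eqref{Lambda}.

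\emph{The decomposition.} For special $r$, let $r^-$ be the preceding special integer, with $1^-=0$. To $(I_R,\G_U)\in\U_r$ assign the restrictions to $I_R$ of those terms of $G$ whose tubes are attached to $U$, have rank in $(r^-,r]$, and have intervals containing $I_R$. Let $G_r$ be the sum of everything assigned to $\U_r$.

For given $s$ and $U$, the terms not yet assigned are those whose rank exceeds the last special integer $\le r_U(s)$. If $2^j\le r_U(s)<2^{j+1}$, there are at most $\delta2^j$ of them. Assign them, at this $s$, to the tube of $\U_{2^j}$ that comes from $U$ and lies over $s$. Let $G_j'$ be the sum of these terms. Then
\[
G=\sum_{r\text{ special}}G_r+\sum_{0\le j<n}G_j'.
\]

The function $G_j'$ is built from $\delta2^j$-packets on $\U_{2^j}$, and $g(2^j)=1/n$ does not involve $\delta$. By Lemma \ref{split}, Lemma \ref{key}(i), \eqref{budget} and \eqref{Lambda},
\[
\sum_j\|G_j'\|_2\le L^C(\delta\Theta)^{1/2},
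\]
with $C$ independent of $\delta$. In view of \eqref{contra}, we can now fix $\delta$, with $1/\delta\lessapprox1$, such that
\begin{equation}\label{left}
\sum_j\int_F|G_j'|\le\la\Theta/4.
\end{equation}

In $G_r$, the set of thin tubes assigned to a wide tube $T$ does not depend on $s\in I_T$. Each of them satisfies $\|\G_R-\G_T\|_{I_T}\le30/\beta$. Freeze the functions $\G_R-\G_T$ at the left endpoints of $K$ equal subintervals of $I_T$. By \eqref{budget}, this changes $G_r$ by $O(\Theta/(\beta K))$ in $L^1$. Now split $\U_r$ by Lemma \ref{split}, where $\Lambda\lessapprox1$. Apply Lemma \ref{key}(ii) to the first $\lceil\Lambda L^2\rceil$ families. The other families contribute $O(e^{-L^2}\Theta)$ in $L^1$. Summing over the $\lessapprox1$ special values of $r$ and using \eqref{contra}, we obtain
\[
\sum_r\int_F|G_r|\lessapprox e^{-L^{1/4}}(|F|\Theta)^{1/2}+\la^{-1/2}|F|+\la^{10}\Theta\lessapprox e^{-L^{1/4}}\la\Theta.
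\]
For small $\la$, this and \eqref{left} contradict \eqref{lower}. The lemma is proved.

\end{document}
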